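\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Tr}{Tr}

\title{The minimal index of a typical number ring}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The minimal index of an order is the least index of a subring generated by one element. For an order of discriminant $\Delta$ in a primitive number field of degree $n$, it is $O(|\Delta|^{(n-2)/4})$. We prove that this bound gives the typical size. For every $n\geq 3$, the minimal index of the ring attached to a binary form of degree $n$, divided by $|\Delta|^{(n-2)/4}$, has a limiting distribution on $(0,\infty)$. In particular, $100\%$ of these rings are not monogenic. We prove the same limit theorem for $S_n$-fields ordered by discriminant when $n=3,4,5$.
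\end{abstract}

\tableofcontents

\section{Introduction}

\paragraph{Context.} Fix $n\geq3$, and let $R$ be a ring of rank $n$ over $\Z$ with discriminant $\Delta\neq0$. Its \emph{minimal index} is
\[ m(R)=\min_{\xi\in R}\,[R:\Z[\xi]], \]
and $R$ is \emph{monogenic} if $m(R)=1$. For a number field $K$ we put $m(K)=m(\mathcal O_K)$. If $\xi$ has distinct conjugates $\xi_1,\dots,\xi_n$, then
\begin{equation}\label{eq_index}
[R:\Z[\xi]]=|\Delta|^{-1/2}\prod_{i<j}|\xi_i-\xi_j|.
\end{equation}
Minkowski's theorem provides $\xi\in R\setminus\Z$ with all $|\xi_i-\xi_j|\ll_n|\Delta|^{1/(2n-2)}$. If $R$ is an order in a primitive field, meaning one with no intermediate subfields, then these conjugates are distinct, and so
\begin{equation}\label{eq_upper}
m(R)\ll_n|\Delta|^{(n-2)/4}.
\end{equation}

How large is $m(R)$ for most $R$? The difficulty lies in the lower bound, because an element of small index can be enormous if its conjugates fall into tight clusters. The available bound for its size comes from linear forms in logarithms, and is exponential in a power of $|\Delta|$. The weakest form of the question is already a familiar conjecture: one expects $m(K)>1$ for $100\%$ of fields of degree $n$ (see \cite{ABS1,ABS2}).

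\paragraph{Results of this paper.} An integral binary form $f=a_0x^n+\dots+a_ny^n$ determines a ring $R_f$ of rank $n$ and discriminant $\Delta(f)$. Let $\mathcal F(H)$ be the set of such forms with $\Delta(f)\neq0$ and $\max_i|a_i|\leq H$. We answer the question for this family in every degree.

\begin{theorem}\label{thm_binary}
For each $n\geq3$ there is a probability measure $\nu_n$ on $(0,\infty)$ such that, for every bounded continuous function $\chi$ on $[0,\infty)$,
\[ \lim_{H\to\infty}\frac1{\#\mathcal F(H)}\sum_{f\in\mathcal F(H)}\chi\!\left(\frac{m(R_f)}{|\Delta(f)|^{(n-2)/4}}\right)=\int\chi\,d\nu_n. \]
\end{theorem}

Since $\nu_n$ has no mass at $0$, we obtain the following lower bound, which is best possible by \eqref{eq_upper}.

\begin{corollary}\label{cor_binary}
Let $n\geq 3$, and let $\psi(H)$ be any function tending to $0$. Then
\[ \lim_{H\to\infty}\frac{\#\{f\in\mathcal F(H): m(R_f)\leq\psi(H)\,|\Delta(f)|^{(n-2)/4}\}}{\#\mathcal F(H)}=0. \]
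In particular, $R_f$ is not monogenic for $100\%$ of forms $f$.
\end{corollary}

By \cite[Theorem 2]{BSW}, $R_f$ is the ring of integers of a number field for a positive proportion of $f$. The corollary therefore also holds within that subfamily. In the degrees where all $S_n$-fields can be counted, we may order by discriminant instead.

\begin{theorem}\label{thm_fields}
Let $n\in\{3,4,5\}$. When the $S_n$-fields $K$ of degree $n$ are ordered by $|\Delta_K|$, the ratio $m(K)/|\Delta_K|^{(n-2)/4}$ has a limiting distribution, which is a probability measure on $(0,\infty)$.
\end{theorem}

We do not treat the ordering by discriminant when $n\geq6$. Both theorems follow from Theorem \ref{thm_main}, which says that in any graded family with Galois group $S_n$, the minimal index is nearly always attained by an element with bounded coordinates.

\paragraph{Methods.} View $R/\Z$ as a lattice $\Lambda$ of rank $r=n-1$, scaled to have covolume $\asymp1$. Suppose it has an element of size about $e^L$ whose index is $O(|\Delta|^{(n-2)/4})$. Then $a\Lambda$ has a very short vector, for one of boundedly many matrices $a\in\SL_r(\R)$ of norm $e^{O(L)}$. If the parameter of the ring were a random real point, the non-divergence estimate of Kleinbock and Margulis \cite{KM} would show that this is rare. Our parameters are integers of size $H$, however, and $L$ may be as large as a power of $H$. The bad set could then have tiny measure and still contain every integer point.

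Our main tool is Theorem \ref{thm_nondiv}, a non-divergence estimate at integer points that is uniform in $L$. We restrict to a line with coordinate $s$ in the parameter space, and study vectors of the dual lattice that depend polynomially on $s$. There are three steps.
\begin{itemize}
\item Applying the Kleinbock--Margulis argument to subspaces of $\Q(s)^r$, we show that on most short intervals no such polynomial vector is very small. This uses the irreducibility of the monodromy.
\item A volume estimate then produces $r$ independent polynomial vectors, none of them very large.
\item Each bad integer in the interval is a zero of their determinant, with multiplicity at least a fixed fraction of its degree. So the interval contains only $O(1)$ bad integers.
\end{itemize}
This saves a power of $H$ in each dyadic range with $L\gg\log H$. By a theorem of Gy\H{o}ry, only $O(\log H)$ ranges occur.

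\paragraph{Relation to existing results.} Hall \cite{Hall} showed that $m(K)$ is unbounded for cubic fields, and Smith \cite{Smith} gave a construction in every degree. Thunder and Wolfskill \cite{TW} bounded $m(K)$ in terms of the degree and discriminant. Kim and Wolske \cite{KW} found families with a quadratic subfield in which it is large relative to the discriminant. These lower bounds concern special fields. The closest statistical results in the literature are those of Alp\"oge, Bhargava and Shnidman \cite{ABS1,ABS2}, who showed that a positive proportion of cubic fields, and of quartic fields, have $m(K)>1$ without any local obstruction.

The closest work in method is that of Diao \cite{Diao}. Building on the approximate determinant method of Heath-Brown \cite{HB} and Reuss \cite{Reuss}, he proved that the fundamental solution of Pell's equation exceeds any fixed power of $D$ for almost all $D$. His auxiliary polynomials, like ours, are linear in the large unknowns and of high degree in the parameter. His estimate covers solutions of logarithmic size up to about $(\log D)^{3/2}$. To remove the restriction on size we use vanishing to high order, with Eisenstein's bound for denominators and a determinant as zero estimate. These devices come from Siegel's method for $G$-functions; see \cite{Bombieri,Chudnovsky}. The passage from a decomposable form to a small product of independent linear factors is in the spirit of Schmidt \cite{Schmidt}.

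\paragraph{Structure of this paper.} Section \ref{sec_prelim} introduces graded families and their lattices. Section \ref{sec_monodromy} derives a lower bound for polynomial vectors from the hypothesis on the Galois group. The non-divergence estimate is proved in \S\ref{sec_nondiv} and applied to the index in \S\ref{sec_index}.

\section{Preliminaries}\label{sec_prelim}

Put $r=n-1$ and $N=(n-1)(n-2)/2$. We write $|\cdot|$ for the standard Hermitian norm on $\bC^r$ and its exterior powers, $\|\cdot\|$ for the operator norm, and $x\cdot y$ for the bilinear dot product. A matrix and its exterior powers are denoted by the same letter.

\subsection{Graded families of rings}\label{subsec_families}

Let $V$ be affine $d$-space, and give $\Z[v]=\Z[v_1,\dots,v_d]$ its usual grading.

\begin{definition}
A \emph{graded $S_n$-family} of weight $w\geq1$ is a graded commutative $\Z[v]$-algebra $\mathcal R$ with the following properties.
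\begin{enumerate}
\item It is free as a module, with basis $1,\omega_1,\dots,\omega_r$, where each $\omega_j$ is homogeneous of degree $w$.
\item $\mathcal R\otimes\bC(v)$ is a field whose Galois closure over $\bC(v)$ has group $S_n$.
\end{enumerate}
\end{definition}

The rings $R_f$ form such a family, with $d=n+1$ and $w=1$. Here $\omega_j=a_0\vartheta^j+\dots+a_{j-1}\vartheta$, where $\vartheta$ is a root of the generic polynomial $f(x,1)$; see \cite{Nakagawa,Wood}.

Fix a graded $S_n$-family. Write $R_v$ for its specialisation at $v$, and $\Delta(v)$ for the discriminant. For $\xi=\sum_jx_j\omega_j$, the \emph{index form} $I_v(x)$ is defined by
\[ 1\wedge\xi\wedge\dots\wedge\xi^{n-1}=I_v(x)\,(1\wedge\omega_1\wedge\dots\wedge\omega_r). \]
The characteristic polynomial of $\xi$ has discriminant $I_v(x)^2\Delta(v)$. As polynomials in $v$, the index form and the discriminant are homogeneous of degrees $wN$ and $2wr$, whose ratio is $(n-2)/4$. If $v\in V(\Z)$ and $\Delta(v)\neq0$, then $m(R_v)$ is the least nonzero value of $|I_v|$ on $\Z^r$. The extension $\mathcal R\otimes\bC(v)$ of $\bC(v)$ has no intermediate fields, so
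\begin{equation}\label{eq_nonzero}
I_v(x)\text{ is a nonzero polynomial in $v$, for every }x\in\Z^r\setminus\{0\}.
\end{equation}

\subsection{The lattice of a ring}\label{subsec_lattice}

Let $F(Z,v)$ be the characteristic polynomial of $\omega_1$, and let $\delta(v)$ be its discriminant. By \eqref{eq_nonzero}, $\delta$ is a nonzero homogeneous polynomial. Suppose that $v\in V(\bC)$ and $\delta(v)\neq0$. Label the homomorphisms $\sigma_1,\dots,\sigma_n:R_v\to\bC$, and put $\beta_i=\sigma_i(\omega_1)$. These are the roots of $F(Z,v)$, and $\beta_i=O(|v|^w)$.

Let $E=\{y\in\bC^n:\sum_iy_i=0\}$, an irreducible unitary representation of $S_n$. The map
\[ E\to\bC^r,\qquad y\mapsto\Big(\sum_i\sigma_i(\omega_j)y_i\Big)_{1\leq j\leq r} \]
is an isomorphism. Let $G(v)$ be its inverse. The $j$th column of $G(v)$ is $(\sigma_i(\omega_j^*))_i$, where $1^*,\omega_1^*,\dots,\omega_r^*$ is the dual basis for the trace form. All the traces $\Tr(\omega_j^*\omega_1^l)$ lie in $\Z[v]$, so Cramer's rule gives $\delta\omega_j^*=g_j(\omega_1,v)$ for some $g_j\in\Z[Z,v]$. Thus
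\begin{equation}\label{eq_G}
\text{the $j$th column of }\delta(v)G(v)\text{ is }\big(g_j(\beta_i,v)\big)_{1\leq i\leq n}.
\end{equation}
With the corresponding labelling, $G(Hv)=H^{-w}G(v)$.

The cover of $\{\delta\neq0\}$ that parametrises orderings of the roots is irreducible over $\bC$. By Bertini's theorem \cite[Theorem 3.3.1]{Lazarsfeld}, so is its restriction to a general line. We can therefore fix a nonzero $b\in V(\Z)$ such that every $\varphi_0\in V(\R)$ outside a proper algebraic subset is \emph{regular}, in the following sense: $\delta(\varphi_0)\neq0$, and the roots of $F(Z,\varphi_0+ub)$ have monodromy group $S_n$ as $u$ varies in $\bC$.

Fix a regular $\varphi_0$. Choose $0<\rho<1$ and a closed ball $\cU\subset V(\R)$ centred at $\varphi_0$, so that the $\beta_i$ are distinct holomorphic functions on a neighbourhood of
\[ \{\varphi+ub:\ \varphi\in\cU,\ u\in\bC,\ |u|\leq5\rho\}. \]
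On this set $G$, $G^{-1}$, $\delta$ and $\delta^{-1}$ are bounded. Implied constants may depend on all of these choices.

At the real points of this set, complex conjugation permutes the $\sigma_i$ by a fixed permutation $\iota$. The columns of $G$ then lie in the real form $\{y\in E:y_{\iota(i)}=\overline{y_i}\}$, on which the Hermitian product is real. We use an orthonormal basis of this real form to identify $E$ with $\bC^r$. Then $G$ takes values in $\GL_r(\bC)$ and is real at real points.

Put $\Gamma={}^tG^{-1}$. The lattice attached to $R_\varphi$ is $\Gamma(\varphi)\Z^r$. Let $\mathbf e_1,\dots,\mathbf e_n$ be the standard basis of $\bC^n$, and let $l_{ij}$ be the linear form on $\bC^r$ given by the dot product with $\mathbf e_i-\mathbf e_j\in E=\bC^r$. For $\xi=\sum_jx_j\omega_j\in R_\varphi$, the definitions give
\begin{equation}\label{eq_lij}
l_{ij}(\Gamma(\varphi)x)=\sigma_i(\xi)-\sigma_j(\xi).
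\end{equation}

\subsection{Denominators}

The following is a form of Eisenstein's theorem.

\begin{lemma}\label{lem_eisenstein}
Let $v\in V(\Z)$ with $\delta(v)\neq0$. Label the roots continuously near $v$, and write
\[ G(v)^{-1}G(v+\zeta b)=\sum_{j\geq0}U_j\zeta^j. \]
Then $\delta(v)^{3j}U_j$ is an integer matrix for every $j\geq0$.
\end{lemma}

\begin{proof}
Write $\delta=\delta(v)$, and let $\overline\Z$ be the ring of algebraic integers. Let $\beta$ be a root of $F(Z,v)$. Put $\varpi=(\partial F/\partial Z)(\beta,v)$, which divides $\delta$ in $\overline\Z$. We have
\[ F(\beta+\varpi y,\,v+\varpi^2\zeta'b)=\varpi^2\big(y+y^2h_1(y)+\zeta'h_2(y,\zeta')\big) \]
with polynomials $h_1,h_2$ over $\overline\Z$. By successive substitution, the root $y(\zeta')$ with $y(0)=0$ lies in $\overline\Z[[\zeta']]$. Hence each $\beta_i(v+\zeta b)$ lies in $\overline\Z[[\zeta/\delta^2]]$. So does $\delta/\delta(v+\zeta b)$.

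The entries of $G(v)^{-1}G(v+\zeta b)$ are the series
\[ \delta(v+\zeta b)^{-1}\sum_i\sigma_i(\omega_l)\,g_{l'}\big(\beta_i(v+\zeta b),v+\zeta b\big), \]
where $\sigma_i(\omega_l)\in\overline\Z$ is evaluated at $v$. The Galois group of $\overline\Q/\Q$ permutes the summands. It follows that $\delta^{2j+1}U_j$ is an integer matrix. This proves the claim for $j\geq1$, and $U_0$ is the identity.
\end{proof}

\subsection{Two results from the literature}

\begin{theorem}[{Gy\H{o}ry \cite{Gyory}; see also \cite[Theorem 6.1.2]{EG}}]\label{thm_gyory}
There is a constant $c=c(n)$ with the following property. If a monic integer polynomial of degree $n$ has discriminant $D\neq0$, then any two of its roots differ by at most $\exp(c|D|^c)$.
\end{theorem}

The cited results give a bound of this shape for the height of an integer translate of the polynomial, which implies the statement above.

A continuous function $\psi\geq0$ on an interval is \emph{$(4,\alpha)$-good} if, for every open subinterval $\cB$ and every $\theta>0$,
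\[ |\{z\in\cB:\psi(z)<\theta\}|\leq4\,(\theta/\sup\nolimits_{\cB}\psi)^\alpha\,|\cB|. \]
By the Remez inequality, the absolute value of a real polynomial of degree at most $D$ is $(4,1/D)$-good. It follows from the definition that a continuous supremum of such functions is also $(4,1/D)$-good.

\begin{theorem}[{Kleinbock--Margulis \cite[Theorem 4.1]{KM}}]\label{thm_KM}
Let $\cB$ be an open interval, and let $\widetilde\cB$ be the concentric interval $3^r$ times as long. Let $\cS$ be a partially ordered set whose chains have at most $r$ elements, and let $0<\theta_1\leq\theta_2$. Suppose that functions $\psi_W$ on $\widetilde\cB$, indexed by $W\in\cS$, satisfy:
\begin{enumerate}
\item each $\psi_W$ is $(4,\alpha)$-good;
\item $\sup_\cB\psi_W\geq\theta_2$ for each $W$;
\item for each $z\in\widetilde\cB$, only finitely many $W$ have $\psi_W(z)<\theta_2$.
\end{enumerate}
Then for all $z\in\cB$ outside a set of measure $O_r((\theta_1/\theta_2)^\alpha|\cB|)$, there is a possibly empty chain $\Sigma\subset\cS$ such that $\theta_1\leq\psi_W(z)\leq\theta_2$ for $W\in\Sigma$, and $\psi_W(z)\geq\theta_2$ for each $W\notin\Sigma$ that is comparable with every element of $\Sigma$.
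\end{theorem}

It will be important that the implied constant is independent of $\alpha$.

\section{Consequences of large monodromy}\label{sec_monodromy}

In this section we show that no matrix of determinant $1$ can strongly contract a polynomial family of subspaces throughout a disc. We first transfer bounds from one branch of an algebraic function to the others. Call a disc \emph{admissible} if its centre $u_0$ and radius $\varrho$ satisfy $|u_0|\leq\rho$ and $0<\varrho\leq\rho$.

\begin{lemma}\label{lem_propagation}
After shrinking $\cU$, there is a constant $C$ with the following property. Let $\varphi\in\cU$, and let $\Pi\in\bC[u,Z_1,\dots,Z_n]$ have total degree at most $q$. For $\pi\in S_n$ put
\[ f_\pi(u)=\Pi\big(u,\beta_{\pi(1)}(\varphi+ub),\dots,\beta_{\pi(n)}(\varphi+ub)\big). \]
Then for every admissible disc $\mathcal D$ of radius $\varrho$,
\[ \max_\pi|f_\pi(0)|\leq(4\rho/\varrho)^{Cq}\sup_{\mathcal D}|f_{\mathrm{id}}|. \]
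\end{lemma}

\begin{proof}
For $u\in\bC$, let $h(u)$ be the maximum of $|\Pi(u,\cdot)|$ over all orderings of the roots of $F(Z,\varphi+ub)$. We may assume that $h$ is not identically zero. The function $h$ is continuous, and $\log h$ is subharmonic away from the finitely many branch points, hence on all of $\bC$. Also $h(u)=O(|u|^{wq})$ as $u\to\infty$.

Put $h^*(R)=\max_{|u|\leq R}h(u)$. Fix $R>5\rho$ so that all zeros of $\delta(\varphi_0+ub)$ lie in $|u|<R$. The maximum principle for $\log h(u)-wq\log|u|$ on $|u|\geq R$ gives
\begin{equation}\label{eq_doubling}
h^*(2R)\leq2^{wq}h^*(R).
\end{equation}

Take first $\varphi=\varphi_0$. By regularity, every ordering of the roots at every point of $|u|=R$ is reached from the given ordering at $0$ by continuation along a path in $|u|\leq R$ that avoids the branch points. Cover such a path by a chain of closed discs $\mathcal D_0,\dots,\mathcal D_l$, starting with $\mathcal D_0\subset\{|u|\leq\rho\}$. We require that each centre lie in the interior of the preceding disc, and that the discs with doubled radii lie in $|u|<2R$ and contain no branch point. By compactness, finitely many chains account for all points of the circle and all orderings. By continuity of the roots, the same chains work for every $\varphi\in\cU$ once $\cU$ is small enough.

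Now apply Hadamard's three circles theorem successively along each chain. With $m_0=\sup_{|u|\leq\rho}|f_{\mathrm{id}}|$, we get
\[ h^*(R)\leq m_0^{\theta}\,h^*(2R)^{1-\theta}, \]
where $\theta\in(0,1)$ depends only on the chains. Combined with \eqref{eq_doubling}, this gives $h^*(2R)\leq2^{Cq}m_0$ for $C=w/\theta$.

Finally, let $S(t)$ be the maximum of $|f_{\mathrm{id}}|$ on $|u-u_0|\leq t$, where $u_0$ is the centre of $\mathcal D$. Then $S(2\rho)\geq m_0$, so
\[ S(4\rho)\leq h^*(2R)\leq2^{Cq}S(2\rho). \]
Since $\log S$ is convex in $\log t$, it follows that $S(2\rho)\leq(2\rho/\varrho)^{Cq}S(\varrho)$. Therefore $h(0)\leq h^*(2R)\leq(4\rho/\varrho)^{Cq}S(\varrho)$.
\end{proof}

\begin{lemma}\label{lem_average}
Let $a\in\SL_r(\R)$, and let $y\in\bigwedge^m E$ be decomposable. Then $\max_{\pi\in S_n}|a\pi y|\geq|y|$.
\end{lemma}

\begin{proof}
We may assume that $|y|=1$. Let $\mathrm{pr}$ be the orthogonal projection onto the subspace defined by $y$. Take an orthonormal basis $\mathbf f_1,\dots,\mathbf f_r$ of eigenvectors of ${}^ta\,a$, with eigenvalues $e^{2t_i}$, so that $\sum_it_i=0$. Write $y=\sum_Jy_J\mathbf f_J$ in the induced basis of the exterior power. Then $\sum_{J\ni i}|y_J|^2=\langle\mathrm{pr}\,\mathbf f_i,\mathbf f_i\rangle$. By concavity of the logarithm,
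\[ \log|ay|\geq\sum_J|y_J|^2\sum_{i\in J}t_i=\sum_it_i\langle\mathrm{pr}\,\mathbf f_i,\mathbf f_i\rangle. \]
Replace $y$ by $\pi y$ and average over $\pi$. By Schur's lemma the average of $\pi\circ\mathrm{pr}\circ\pi^{-1}$ is a scalar. Hence the average of $\log|a\pi y|$ is at least $0$.
\end{proof}

\begin{proposition}\label{prop_lower}
There is $C_1\geq1$ with the following property. Let $\varphi\in\cU$, $a\in\SL_r(\R)$, $1\leq m\leq r$ and $q\geq1$. Let $p(u)\in\bigwedge^m\bC[u]^r$ have degree at most $q$, and suppose that $p(0)$ is decomposable. Then for every admissible disc $\mathcal D$ of radius $\varrho$,
\[ \sup_{u\in\mathcal D}|aG(\varphi+ub)p(u)|\geq(\varrho/C_1)^{C_1q}\,|p(0)|. \]
\end{proposition}

\begin{proof}
Put $y(u)=\delta(\varphi+ub)^mG(\varphi+ub)p(u)\in\bigwedge^mE$. By \eqref{eq_G}, its coordinates are polynomials of degree $O(q)$ in $u,\beta_1,\dots,\beta_n$, and permuting the $\beta_i$ produces the vectors $\pi y(u)$. Apply Lemma \ref{lem_propagation} to $\lambda(ay(u))$ for each linear form $\lambda$ of norm $1$. Together with Lemma \ref{lem_average}, this gives
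\[ |p(0)|\ll|y(0)|\leq\max_\pi|a\pi y(0)|\leq(4\rho/\varrho)^{O(q)}\sup_{\mathcal D}|ay|. \]
The constants do not depend on $a$, and $\delta$ is bounded, so the proposition follows.
\end{proof}

\section{Non-divergence at integer points}\label{sec_nondiv}

\subsection{Statement and choice of parameters}

Let $\cU'$ be the open ball concentric with $\cU$ and of half its radius.

\begin{theorem}\label{thm_nondiv}
For each $0<\epsilon<1$ there is $\eta>0$ with the following property. Let $H,L\geq1$, and let $a\in\SL_r(\R)$ satisfy $\|a\|,\|a^{-1}\|\leq e^L$. Then the number of $v\in V(\Z)\cap H\cU'$ such that the lattice $a\Gamma(v/H)\Z^r$ has a nonzero vector of length at most $e^{-\epsilon L}$ is
\[ \ll_\epsilon H^d\,(e^{-\eta L}+H^{-\eta}). \]
\end{theorem}

No relation between $H$ and $L$ is assumed. For the rest of this section, implied constants may depend on $\epsilon$. Set
\[ \gamma=\frac{\epsilon}{6r},\qquad\kappa=\frac{32}{\gamma},\qquad\tau=\frac{\gamma}{24r\kappa C_1}. \]
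Let $Q$ be a real number, sufficiently large in terms of $\epsilon$ and the fixed data, such that $L\geq\frac1{10}\log Q$. We will eventually take $Q=\min(H,e^{10L})$. Put
\[ k=\frac{L}{\log Q}\geq\frac1{10},\qquad A=\lceil\kappa k\rceil\leq2\kappa k,\qquad T=Q^\tau\leq Q^{1/2}. \]
Any quantity $e^{O(k)}$ is $e^{o(L)}$ as $Q\to\infty$, uniformly in $L$.

Fix $\varphi\in\cU$, and put $a^*={}^ta^{-1}$ and
\[ M(s)=a^*G(\varphi+sb/Q). \]
For real $s$, the lattice $M(s)\Z^r$ is dual to $a\Gamma(\varphi+sb/Q)\Z^r$. For real $z$ and a vector-valued function $f$, write
\[ \|f\|_z=\sup\{|f(s)|:s\in\bC,\ |s-z|\leq T\}. \]
A \emph{section} is an element of $\Z[s]^r$ of degree less than $A$. A point $z\in[-\rho Q/2,\rho Q/2]$ is \emph{exceptional} if some nonzero section $P$ satisfies $\|MP\|_z<e^{-\gamma L}$.

\subsection{Exceptional points are rare}

\begin{proposition}\label{prop_exceptional}
The set of exceptional points has measure $\ll Q^{1-\eta_1}$, for some $\eta_1>0$ depending only on $\epsilon$ and the fixed data.
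\end{proposition}

\begin{proof}
Let $\cB$ be an open interval with centre $z_0\in[-\rho Q/2,\rho Q/2]$ and radius $Q^{1-\tau}$. It suffices to show that the exceptional points in $\cB$ have measure $\ll Q^{-\eta_1}|\cB|$.

We first replace $M$ by a polynomial. Let $\widetilde G(s)$ be the Taylor polynomial of $G(\varphi+sb/Q)$ at $z_0$ of degree $J=\lceil6k/\tau\rceil$, and put $\widetilde M=a^*\widetilde G$. On the disc $|s-z_0|\leq(3^r+1)Q^{1-\tau}$, Cauchy's estimate bounds the error in $\widetilde G$ by $O(Q^{-\tau J/2})=O(e^{-3L})$. Hence $\widetilde MM^{-1}=1+O(e^{-L})$ there, and
\begin{equation}\label{eq_compare}
\tfrac12|M(s)y|\leq|\widetilde M(s)y|\leq2|M(s)y|\qquad\Big(y\in\textstyle\bigwedge^m\bC^r,\ 1\leq m\leq r\Big).
\end{equation}

Let $\cS$ be the set of nonzero $\Q(s)$-subspaces of $\Q(s)^r$ that are spanned by sections, ordered by inclusion. For $W\in\cS$ of dimension $m$, let $p_W\in\bigwedge^m\Z[s]^r$ be a generator of $\bigwedge^mW$ whose coordinates have no common factor in $\Z[s]$. It is unique up to sign and has degree at most $rA$. Thus $\widetilde Mp_W$ has degree at most $D=r(J+A)\ll k$. Put
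\[ \psi_W(z)=\|\widetilde Mp_W\|_z,\qquad\theta_1=e^{-2\gamma L/3},\qquad\theta_2=e^{-\gamma L/3}. \]
We verify the hypotheses of Theorem \ref{thm_KM} with $\alpha=1/D$.

The function $\psi_W$ is the supremum of the functions $|\mathrm{Re}\,\lambda((\widetilde Mp_W)(z+\zeta))|$, over $|\zeta|\leq T$ and linear forms $\lambda$ of norm $1$. So it is $(4,1/D)$-good. By \eqref{eq_compare}, a bound for $\psi_W(z)$ bounds the integer coefficients of $p_W$. This gives the third hypothesis.

For the second hypothesis, let $\mathcal D$ be the disc with diameter $\cB$. By Bernstein's lemma, the supremum on $\mathcal D$ of a polynomial of degree at most $D$ is at most $3^D$ times its supremum on $\cB$. The vector $p_W(0)$ is integral and decomposable, and it is nonzero because $s$ does not divide $p_W$. Apply Proposition \ref{prop_lower} to $a^*$ and $p_W(Qu)$, with $\varrho=Q^{-\tau}$ and $q=rA$. For large $Q$ we obtain
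\[ \sup_\cB\psi_W\geq\tfrac12\,3^{-D}\sup_{\mathcal D}|Mp_W|\geq\tfrac12\,3^{-D}Q^{-2\tau C_1rA}\geq\tfrac12\,3^{-D}e^{-\gamma L/6}\geq\theta_2. \]

Since $D\ll k$, we have $(\theta_1/\theta_2)^{1/D}\leq Q^{-\eta_1}$ for a constant $\eta_1>0$. It remains to show that a point $z$ admitting a chain $\Sigma$ as in Theorem \ref{thm_KM} is not exceptional.

Let $P$ be a nonzero section. Let $W$ be the largest element of $\Sigma\cup\{0\}$ that does not contain $P$, with the conventions $p_0=1$ and $\psi_0=1$. Then $W'=W+\Q(s)P$ lies in $\cS$ and is comparable with every element of $\Sigma$. Therefore $\psi_{W'}(z)\geq\theta_1$, while $\psi_W(z)\leq1$. By Gauss's lemma, $p_W\wedge P=c\,p_{W'}$ for some nonzero $c\in\Z[s]$.

Write $\mathsf m(f)$ for the geometric mean of $|f|$ on the circle $|s-z|=T$. This is multiplicative in $f$, and $\mathsf m(c)\geq1$ by Jensen's formula. For a scalar polynomial $f$ of degree at most $D$, Mahler's inequality gives
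\[ \|f\|_z\leq2^D\mathsf m(f)\leq2^D\mathsf m(cf)\leq2^D\|cf\|_z. \]
Applying this to $f=\lambda(\widetilde Mp_{W'})$ for all linear forms $\lambda$ of norm $1$, we find
\[ \theta_1\leq\psi_{W'}(z)\leq2^D\|\widetilde Mp_W\wedge\widetilde MP\|_z\leq2^D\|\widetilde MP\|_z\leq2^{D+1}\|MP\|_z. \]
For large $Q$ this implies $\|MP\|_z\geq e^{-\gamma L}$.
\end{proof}

\subsection{Construction of independent sections}

\begin{proposition}\label{prop_sections}
Suppose that $z\in[-\rho Q/2,\rho Q/2]$ is not exceptional. Then there are sections $P_1,\dots,P_r$, linearly independent over $\Q(s)$, such that $\|MP_j\|_z\leq e^{\epsilon L/2}$ for each $j$.
\end{proposition}

\begin{proof}
The sections form a lattice of covolume $1$ in the $rA$-dimensional space of $P\in\R[s]^r$ of degree less than $A$. Let $\mathcal K$ be the symmetric convex body $\|MP\|_z\leq1$ in this space. We claim that
\begin{equation}\label{eq_volume}
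\vol(\mathcal K)^{1/(rA)}\geq e^{-\gamma L}.
\end{equation}

Write $M(z+\zeta)=M(z)U(\zeta)$. The matrix $U$ has real Taylor coefficients and $U(0)=1$. It does not involve $a$, and $U^{\pm1}$ are bounded on $|\zeta|\leq\rho Q$. Given $q_0,\dots,q_{A-1}\in\R^r$, define $P$ by taking $P(z+\zeta)$ to be the part of degree less than $A$ in the Taylor series of
\[ U(\zeta)^{-1}\sum_{i<A}q_i\zeta^i. \]
The linear map $(q_i)\mapsto P$ is a composite of unipotent maps, so it preserves volume.

Suppose that only $q_i$ is nonzero. By Cauchy's estimate, the discarded part of the series is $O(T^A(\rho Q)^{-(A-i)}|q_i|)$ on $|\zeta|\leq T$. Since $\|M^{\pm1}\|\ll e^L$, it follows that
\[ \|MP\|_z\ll T^A\big(1+e^{2L}(\rho Q)^{-(A-i)}\big)\,|M(z)q_i|. \]
We have $\rho Q\geq Q^{1/2}$, so the expression in brackets is at most $2$ when $A-i\geq4k$. For the remaining values of $i$, of which there are at most $4k$, it is at most $2e^{2L}$.

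Hence, for a small constant $c>0$, the body $\mathcal K$ contains the image of the product of ellipsoids
\[ |M(z)q_i|\leq\begin{cases}cA^{-1}T^{-A}&\text{if }A-i\geq4k,\\ cA^{-1}T^{-A}e^{-2L}&\text{otherwise.}\end{cases} \]
Using $|\det M(z)|\asymp1$ and $A\leq T^A$, we deduce that
\[ \vol(\mathcal K)^{1/(rA)}\gg T^{-2A}e^{-8kL/A}\geq e^{-4\kappa\tau L-8L/\kappa}\geq e^{-\gamma L/2}. \]
This proves \eqref{eq_volume} for large $Q$.

Let $\lambda_1\leq\dots\leq\lambda_{rA}$ be the successive minima of $\mathcal K$. As $z$ is not exceptional, $\lambda_1\geq e^{-\gamma L}$. By Minkowski's second theorem, $\prod_i\lambda_i\leq(2e^{\gamma L})^{rA}$. Therefore
\[ \lambda_{(r-1)A+1}\leq2^re^{2r\gamma L}\leq e^{\epsilon L/2}. \]
A proper $\Q(s)$-subspace of $\Q(s)^r$ projects injectively to some $r-1$ of the coordinates. It thus contains at most $(r-1)A$ sections that are linearly independent over $\Q$. So sections realising the first $(r-1)A+1$ minima span $\Q(s)^r$, and we choose the $P_j$ among them.
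\end{proof}

\subsection{Proof of Theorem \ref{thm_nondiv}}

We may assume that $H$ and $L$ are both large, since otherwise the bound is trivial. Fix $v\in V(\Z)\cap H\cU$ and put $\varphi=v/H$. Call an integer $t$ with $|t|\leq\rho H/4$ \emph{bad} if there is a nonzero $x\in\Z^r$ such that
\begin{equation}\label{eq_bad}
|a\Gamma(\varphi+tb/H)x|\leq e^{-\epsilon L}.
\end{equation}
Each point counted in the theorem can be written in $\gg H$ ways as $v+tb$, with $v\in V(\Z)\cap H\cU$ and $t$ bad for $v$. It is therefore enough to show, for each $v$, that the number of bad $t$ is $\ll H(e^{-\eta L}+H^{-\eta})$.

\paragraph{The case $L\geq\frac1{10}\log H$.} Take $Q=H$. Let $z$ be a point that is not exceptional, and let $\mathbf P(s)$ be the matrix whose columns are the sections of Proposition \ref{prop_sections}. Suppose that $t$ is bad and $|t-z|\leq T-1$. Take $x$ as in \eqref{eq_bad}, so that $|{}^tM(t)^{-1}x|\leq e^{-\epsilon L}$. By homogeneity,
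\[ U(\zeta):=M(t)^{-1}M(t+\zeta)=G(v+tb)^{-1}G(v+tb+\zeta b). \]
For each column $P$ of $\mathbf P$, consider the function
\[ \Phi(\zeta)=x\cdot U(\zeta)P(t+\zeta)=\big({}^tM(t)^{-1}x\big)\cdot\big(M(t+\zeta)P(t+\zeta)\big). \]
The second expression shows that $|\Phi|\leq e^{-\epsilon L/2}$ on the unit disc. Every Taylor coefficient of $\Phi$ obeys the same bound. By the first expression and Lemma \ref{lem_eisenstein}, the coefficient of $\zeta^j$ lies in $\delta(v+tb)^{-3j}\Z$. Moreover $1\leq|\delta(v+tb)|^3\leq H^{C}$ for a constant $C$. So this coefficient vanishes whenever $H^{Cj}<e^{\epsilon L/2}$. In other words, $\Phi$ vanishes at $0$ to order at least $\epsilon k/(2C)$.

The row vector ${}^tx\,U(\zeta)\mathbf P(t+\zeta)$ therefore vanishes to this order. Multiplying by the adjugate of $\mathbf P(t+\zeta)$ shows that the same is true of $\det\mathbf P(t+\zeta)\cdot{}^tx\,U(\zeta)$. Since ${}^tx\,U(0)={}^tx\neq0$, the polynomial $\det\mathbf P$ has a zero at $t$ of order at least $\epsilon k/(2C)$. This polynomial is nonzero, and its degree is at most $rA\leq2r\kappa k$. Consequently there are at most $4r\kappa C/\epsilon=O(1)$ bad $t$ with $|t-z|\leq T-1$.

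If $z$ is exceptional, there are trivially at most $2T$ such $t$. Integrating over $z\in[-\rho H/2,\rho H/2]$ and using Proposition \ref{prop_exceptional}, we get
\[ T\cdot\#\{\text{bad }t\}\ll H+TH^{1-\eta_1}. \]
The number of bad $t$ is thus $\ll H^{1-\tau}+H^{1-\eta_1}$.

\paragraph{The case $L<\frac1{10}\log H$.} Take $Q=e^{10L}<H$. Let $t$ be bad, and choose a primitive $x$ satisfying \eqref{eq_bad}. Put $M_t=a^*G(\varphi+tb/H)$. The lattice $M_t(x^\perp\cap\Z^r)$ has rank $r-1$ and covolume
\[ |\det M_t|\,|{}^tM_t^{-1}x|\ll e^{-\epsilon L}. \]
By Minkowski's theorem there is a nonzero $P\in\Z^r$ with $|M_tP|\ll e^{-\epsilon L/(r-1)}$.

Suppose that $|z/Q-t/H|<1/(2H)$ and $|s-z|\leq T$. Then $|s/Q-t/H|\leq2e^{-5L}$, and so $M(s)=(1+O(e^{-3L}))M_t$. Hence $\|MP\|_z<e^{-\gamma L}$, and $z$ is exceptional. Each bad $t$ thus gives an interval of exceptional points of length $Q/H$, and these intervals are disjoint. By Proposition \ref{prop_exceptional}, the number of bad $t$ is $\ll HQ^{-\eta_1}=He^{-10\eta_1L}$.

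The theorem follows, with $\eta=\min(\tau,\eta_1)$. \qed

\section{Lower bounds for the index}\label{sec_index}

\subsection{Statement of the main theorem}

\begin{theorem}\label{thm_main}
Fix a graded $S_n$-family of weight $w$, a bounded set $\Omega\subset V(\R)$, and $B>0$. Let $\mathcal E(H,Y)$ be the set of $v\in V(\Z)\cap H\Omega$ for which there is $x\in\Z^r$ with
\[ |x|>Y\qquad\text{and}\qquad0<|I_v(x)|\leq BH^{wN}. \]
Then
\[ \lim_{Y\to\infty}\limsup_{H\to\infty}\frac{\#\mathcal E(H,Y)}{H^d}=0. \]
\end{theorem}

\subsection{Proof of Theorem \ref{thm_main}}

The next lemma converts a large element of small index into a short vector. We use the notation of \S\ref{subsec_lattice}.

\begin{lemma}\label{lem_short}
There are constants $0<\epsilon<1$ and $C_2\geq1$ with the following property. Let $B'\geq1$, and let $\ell$ be sufficiently large in terms of $B'$. Then there is a set $\mathcal A_\ell$ of at most $C_2$ matrices $a\in\SL_r(\R)$, each with $\|a^{\pm1}\|\leq e^{C_2\ell}$, such that every $y\in\R^r$ with
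\[ 0<\prod_{i<j}|l_{ij}(y)|\leq B',\qquad e^\ell\leq\max_{i<j}|l_{ij}(y)|\leq e^{2\ell} \]
satisfies $|ay|\leq e^{-\epsilon C_2\ell}$ for some $a\in\mathcal A_\ell$.
\end{lemma}

\begin{proof}
Put $c_{ij}=\log|l_{ij}(y)|$ for $i\neq j$, and put $S(\pi)=\sum_{j=1}^rc_{\pi(j),\pi(j+1)}$ for $\pi\in S_n$. The average of $S(\pi)$ is $\frac2n\sum_{i<j}c_{ij}\leq\log B'$.

The largest $c_{ij}$ is at least $\ell$, and the smallest is at most $\log B'$. Since $n\geq3$, we can arrange $1,\dots,n$ around a circle so that each of these two pairs is adjacent. Cutting the circle at one pair or the other gives two orderings whose values of $S$ differ by at least $\ell-\log B'$. Therefore
\[ \min_\pi S(\pi)\leq\log B'-\frac{\ell-\log B'}{n!}\leq-\frac{\ell}{2\cdot n!}. \]
Let $\pi$ attain the minimum, and put $l_j=l_{\pi(j),\pi(j+1)}$. These $r$ forms are linearly independent.

Put $\theta=1/(4r\cdot n!)$ and $t_j=\log|l_j(y)|/(\theta\ell)$. Then $\sum_jt_j\leq-2r$ and $t_j\leq2/\theta$. The integers $\lceil t_j\rceil+1$ have sum at most $0$. Increasing some of them, we obtain integers $m_j$ with
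\[ \sum_jm_j=0,\qquad t_j+1\leq m_j\leq2/\theta+1. \]
There are $O_n(1)$ possibilities for $\pi$ and $(m_j)$. The Hermitian form
\[ h=\sum_je^{-2\theta\ell m_j}|l_j|^2 \]
has determinant $\asymp1$ and eigenvalues $e^{O(\ell)}$, and $h(y)\leq re^{-2\theta\ell}$.

The restriction of $h$ to $\R^r$ has matrix $(h+\overline h)/2$. Its determinant is at least $\det h$, because $\log\det$ is concave. So this matrix equals $c\cdot{}^ta\,a$, where $c\gg1$, $a\in\SL_r(\R)$ and $\|a^{\pm1}\|\leq e^{O(\ell)}$. Then $|ay|\ll e^{-\theta\ell}$. We let $\mathcal A_\ell$ contain one such $a$ for each choice of $\pi$ and $(m_j)$, take $C_2$ large enough, and put $\epsilon=\theta/(2C_2)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
We may assume that $\Omega$ is compact. Its points that are not regular lie in a proper algebraic subset, so they can be covered by finitely many open boxes of arbitrarily small total volume. The rest of $\Omega$ is covered by finitely many of the balls $\cU'$ attached to regular points. It therefore suffices to treat $\Omega=\cU'$.

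Let $v\in\mathcal E(H,Y)$, with $x$ as in the statement. Put $\varphi=v/H$ and $y=\Gamma(\varphi)x$. By homogeneity, $0<|I_\varphi(x)|\leq B$. By \eqref{eq_lij},
\[ 0<\prod_{i<j}|l_{ij}(y)|=|I_\varphi(x)|\,|\Delta(\varphi)|^{1/2}\ll B,\qquad\max_{i<j}|l_{ij}(y)|\asymp|x|. \]
If $Y$ is large, Lemma \ref{lem_short} therefore applies to $y$ for some power of two $\ell\geq\frac13\log Y$.

The characteristic polynomial of $\sum_jx_j\omega_j\in R_v$ is monic and integral. Its discriminant $I_v(x)^2\Delta(v)$ is nonzero and of size at most $H^{O(1)}$, and its roots differ by the numbers $H^wl_{ij}(y)$. Theorem \ref{thm_gyory} gives $\ell\leq H^{O(1)}$. So only $O(\log H)$ values of $\ell$ occur.

For each such $\ell$ and each $a\in\mathcal A_\ell$, apply Theorem \ref{thm_nondiv} with $L=C_2\ell$. Summing the resulting bounds gives
\[ \#\mathcal E(H,Y)\ll H^d\big(Y^{-\eta/3}+H^{-\eta}\log H\big), \]
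which proves the theorem.
\end{proof}

\subsection{The limiting distributions}

For $\varphi\in V(\R)$ and $Y\geq1$, put
\[ \mu_Y(\varphi)=\min_{x\in\Z^r,\ 0<|x|\leq Y}|I_\varphi(x)|,\qquad\mu(\varphi)=\inf_Y\mu_Y(\varphi). \]
Each $\mu_Y$ is continuous. Where $\Delta\neq0$, write $\mu_Y^\circ=\mu_Y/|\Delta|^{(n-2)/4}$ and $\mu^\circ=\mu/|\Delta|^{(n-2)/4}$. These functions are invariant under scaling.

\begin{proposition}\label{prop_attained}
Let $\Omega\subset V(\R)$ be bounded.
\begin{enumerate}
\item $\displaystyle\lim_{Y\to\infty}\limsup_{H\to\infty}H^{-d}\,\#\{v\in V(\Z)\cap H\Omega:\Delta(v)\neq0,\ m(R_v)\neq\mu_Y(v)\}=0.$
\item We have $\mu(\varphi)>0$ for almost every $\varphi\in\Omega$.
\end{enumerate}
\end{proposition}

\begin{proof}
We may take $\Omega$ to be an open box. Put $B=\sup_\Omega\mu_1$. By \eqref{eq_nonzero}, $\mu_Y$ vanishes only on a proper algebraic subset, which contains $O_Y(H^{d-1})$ integer points of $H\Omega$. If $\mu_Y(v)>0$, then $m(R_v)\leq\mu_Y(v)\leq BH^{wN}$, and $m(R_v)<\mu_Y(v)$ forces $v\in\mathcal E(H,Y)$. The first part now follows from Theorem \ref{thm_main}.

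For $Y'>Y$, consider the open set $\{\varphi\in\Omega:0<\mu_{Y'}(\varphi)<\mu_Y(\varphi)\}$. Every integer point of its dilate by $H$ lies in $\mathcal E(H,Y)$. Its volume is therefore at most $\limsup_HH^{-d}\#\mathcal E(H,Y)$. Letting $Y'\to\infty$ gives the same bound for the volume of $\{\varphi\in\Omega:\mu(\varphi)<\mu_Y(\varphi)\}$. This bound tends to $0$ as $Y\to\infty$, and $\mu_Y>0$ almost everywhere. The second part follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_binary}]
Take $\Omega=[-1,1]^{n+1}$. By Proposition \ref{prop_attained}, we may replace $m(R_f)/|\Delta(f)|^{(n-2)/4}$ by $\mu_Y^\circ(f/H)$ in the average, with an error that tends to $0$ as $H\to\infty$ and then $Y\to\infty$. The function $\chi\circ\mu_Y^\circ$ is bounded and continuous almost everywhere. So the new average tends to $2^{-n-1}\int_\Omega\chi\circ\mu_Y^\circ$ as $H\to\infty$.

Now let $Y\to\infty$ and use dominated convergence. This proves the formula, with $\nu_n$ the image under $\mu^\circ$ of the uniform probability measure on $\Omega$. By the second part of the proposition, $\nu_n$ is concentrated on $(0,\infty)$.
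\end{proof}

The displayed statement of Corollary \ref{cor_binary} follows because $\nu_n((0,c])\to0$ as $c\to0$. For its last sentence, take $\psi(H)=1/\log H$ and note that $|\Delta(f)|\geq H$ for $100\%$ of $f\in\mathcal F(H)$.

For Theorem \ref{thm_fields} we recall the parametrisation and counting theorems for $n=3,4,5$ \cite{Davenport,DH,Bh3,Bh4,BhQuartic,BhQuintic}. A uniform account is given in \cite{BH}. Here $V$ is the space of binary cubic forms, of pairs of ternary quadratic forms, or of quadruples of alternating $5\times5$ matrices. It is acted on by a connected group $\mathbf G$.

The structure constants of the associated rings $R_v$ define a graded family of weight $w=1,2,5$ respectively, and $\deg\Delta=d=4,12,40$. The set $\Delta\neq0$ is a single $\mathbf G(\bC)$-orbit, whose stabilisers permute the $n$ homomorphisms $R_v\to\bC$ through the full group $S_n$ \cite{WY}. Since $\mathbf G(\bC)$ is connected, this is a graded $S_n$-family. We use the following facts.
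\begin{enumerate}
\item[(a)] The action of $\mathbf G(\Z)$ amounts to an integral change of basis in $R_v$. For each $S_n$-field $K$ of degree $n$, the $v\in V(\Z)$ with $R_v\cong\mathcal O_K$ form a single orbit.
\item[(b)] The quotient $\cX=\mathbf G(\Z)\backslash\{\varphi\in V(\R):0<|\Delta(\varphi)|\leq1\}$ has finite volume for the measure induced by Lebesgue measure. The number of integral orbits with $|\Delta|\leq X$ for which $R_v$ is an order in an $S_n$-field is $(\vol(\cX)+o(1))X$.
\item[(c)] Maximality of $R_v$ at a prime $p$ is a congruence condition on $v$, of density $c_p$ say. The product $\mathfrak c=\prod_pc_p$ is positive, and the number of $S_n$-fields of degree $n$ with $|\Delta_K|\leq X$ is $(\mathfrak c\vol(\cX)+o(1))X$.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{thm_fields}]
By (a), $\mu^\circ$ descends to $\cX$. Let $\chi:[0,\infty)\to[0,1]$ be continuous, and let $\theta>0$. The group $\mathbf G(\Z)$ acts properly discontinuously on $\{\Delta\neq0\}$. Modulo its kernel, it acts freely outside a closed set of measure zero. So there is a finite union $\Omega$ of closed boxes in $\{0<|\Delta|\leq1\}$ that injects into $\cX$ and has volume at least $\vol(\cX)-\theta$.

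Put $H=X^{1/d}$. By Hilbert's irreducibility theorem, $(\vol(\Omega)+o(1))X$ integer points of $H\Omega$ give orders in $S_n$-fields, and they lie in distinct orbits. By (a) and (b), all but at most $(\theta+o(1))X$ of the fields with $|\Delta_K|\leq X$ are represented by a point $v\in H\Omega$. Let $\lambda_X$ be the measure on $\Omega$ that gives mass $1/X$ to $v/H$ for each of these representatives.

By (c), the total mass of $\lambda_X$ is at least $\mathfrak c\vol(\Omega)-\theta-o(1)$. On the other hand, imposing maximality at finitely many primes shows that every weak limit of the $\lambda_X$ is at most $\mathfrak c$ times Lebesgue measure. Every weak limit therefore differs from $\mathfrak c$ times Lebesgue measure on $\Omega$ by a measure of mass at most $\theta$.

Combining this with Proposition \ref{prop_attained}, we find that for every sufficiently large $Y$,
\[ \frac1X\sum_{|\Delta_K|\leq X}\chi\!\left(\frac{m(K)}{|\Delta_K|^{(n-2)/4}}\right)=\mathfrak c\int_\Omega\chi\circ\mu_Y^\circ+O(\theta)+o(1)\qquad(X\to\infty). \]
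Letting $Y\to\infty$ and then $\theta\to0$ shows that the left side tends to $\mathfrak c\int_\cX\chi\circ\mu^\circ$. By (c), the limiting distribution exists and is the image under $\mu^\circ$ of the normalised measure on $\cX$. It is concentrated on $(0,\infty)$ by the second part of Proposition \ref{prop_attained}.
\end{proof}

\end{document}
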